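\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\title{Mixing for progressions in locally random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

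\begin{abstract}
We prove that four-term progressions $x,xy,xy^2,xy^3$ mix in $\SL_2(\F_q)$, $q$ odd, with a polynomial error term. This problem was left open by Tao, who obtained a qualitative result for diagonalizable $y$. For diagonalizable $y$, we prove polynomial mixing in $\SL_d(\F_q)$ for progressions of every length. We also establish a scaled mixing inequality for progressions of every length in $\SL_2(\Z_p)$, and deduce four-term mixing in $\SL_2(\Z/p^n\Z)$, uniformly in $n$.
\end{abstract}

\section{Introduction}

This work is concerned with counting progressions $x,xy,\dots,xy^k$ in subsets of highly non-abelian groups. We say that such progressions \emph{mix} if their number is approximately what the densities of the subsets predict. We begin with the background of this question.

Gowers \cite{Go} showed that the pattern $x,y,xy$ mixes in a finite group all of whose non-trivial representations have large dimension, and asked about three-term progressions. Tao \cite{Ta} answered this for $\SL_d(\F_q)$. His result was extended by Peluse \cite{Pe1} to finite simple groups, and by Bhangale, Harsha and Roy \cite{BHR} to all quasi-random groups. Tao also took up four-term progressions in $\SL_2(\F_q)$, where he obtained a partial result with two limitations. The step $y$ has to be diagonalizable over $\F_q$, which excludes about half of the group. Moreover, the proof uses the multidimensional Szemer\'edi theorem and gives no polynomial bound. We are not aware of a later improvement in these groups, or of a mixing result in them for five or more terms.

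Our starting point is the multi-scale form of Gowers's argument due to Mallahi-Karai, Mohammadi and Salehi Golsefidy \cite{MMS}. In a \emph{locally random} group, a function living at a small scale is made of representations of large dimension. Convolution therefore hardly sees it, and a Littlewood-Paley decomposition reduces counting to coarse scales. In a $p$-adic group, the dimension is large because an oscillating character of an abelian congruence quotient has a large orbit under conjugation. We show that a strengthening of this orbit condition governs progressions of every length; see Proposition~\ref{prop:main}. It applies both to congruence quotients of $\SL_2(\Z_p)$ and to triangular subgroups of $\SL_d(\F_q)$.

The use of triangular subgroups goes back to \cite{Ta}. Our proof of Proposition~\ref{prop:main} follows the degree lowering method of Peluse \cite{Pe2} and Peluse-Prendiville \cite{PP}. The role of Szemer\'edi's theorem is taken over by an elementary lemma on cubes, which is related to arguments of Shkredov \cite{Sh} and Manners \cite{Ma}.

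A non-diagonalizable semisimple element of $\SL_2(\F_q)$ lies in no triangular subgroup, so Tao's problem requires another idea. We view $\SL_2(\F_q)$ as a quadric and apply the Cauchy-Schwarz inequality along two commuting reflections. This leaves an operator whose spectrum can be estimated with Weil's bound. The argument is specific to four terms. We do not obtain mixing with unrestricted step for longer progressions, for $d\ge3$, or for even $q$.

The results are stated in Section~\ref{s:statements}, and Section~\ref{s:prelim} collects the tools we quote. Sections~\ref{s:cubes} and~\ref{s:ext} contain the general mixing inequality, which is applied in Sections~\ref{s:split} and~\ref{s:padic}. Tao's problem is solved in Section~\ref{s:four}.

\section{Basic definitions and statement of results}\label{s:statements}

We first name the quantity to be estimated. A function is \emph{bounded} if it is measurable and has absolute value at most $1$.

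\begin{definition}
For bounded functions $f_0,\dots,f_k$ on a compact group $G$, let
\[
\Lambda(f_0,\dots,f_k):=\E_{x,y\in G}\prod_{j=0}^k f_j(xy^j),
\]
where the averages are taken with respect to the Haar probability measure.
\end{definition}

Our first theorem removes both limitations of Tao's result.

\begin{theorem}[Four-term mixing]\label{thm:four}
There is an absolute constant $c>0$ such that, for every odd prime power $q$ and all bounded functions $f_0,\dots,f_3$ on $\SL_2(\F_q)$,
\[
\Bigl|\Lambda(f_0,f_1,f_2,f_3)-\prod_{j=0}^3\E f_j\Bigr|\ll q^{-c}.
\]
\end{theorem}

Under Tao's restriction on the step, we can treat every length and every rank.

\begin{theorem}[Long progressions]\label{thm:split}
Let $d,k\ge2$, let $G=\SL_d(\F_q)$, and let $Y\subseteq G$ be the set of elements with $d$ distinct eigenvalues in $\F_q$. Suppose $Y\neq\emptyset$. There is $c=c(d,k)>0$ such that for all bounded $f_0,\dots,f_k$,
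\[
\Bigl|\E_{x\in G,\,y\in Y}\prod_{j=0}^kf_j(xy^j)-\prod_{j=0}^k\E f_j\Bigr|\ll_{d,k}q^{-c}.
\]
\end{theorem}

\begin{corollary}[Szemer\'edi's theorem with a power saving]\label{cor:sz}
For $d,k\ge2$ there are $C,c>0$ such that every subset of $\SL_d(\F_q)$ of density at least $Cq^{-c}$ contains a progression $x,xy,\dots,xy^k$ with distinct terms.
\end{corollary}

The next result is an analogue for progressions of the scaled mixing inequality of \cite{MMS}. For $f$ on $\SL_2(\Z_p)$ and $\eta=p^{-n}$, let $f_\eta$ be the average of $f$ over the cosets of the principal congruence subgroup of level $p^n$.

\begin{theorem}[Scaled mixing inequality for progressions]\label{thm:scaled}
For $k\ge2$ there is $c=c(k)>0$ with the following property. If $p$ is an odd prime, $\eta=p^{-n}$ with $n\ge1$, and $f_0,\dots,f_k$ are bounded functions on $\SL_2(\Z_p)$, then
\[
\bigl|\Lambda(f_0,\dots,f_k)-\Lambda((f_0)_\eta,\dots,(f_k)_\eta)\bigr|\ll_k\eta^{c}.
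\]
\end{theorem}

Taking $n=1$ and $k=3$, and applying Theorem~\ref{thm:four}, we obtain the following.

\begin{corollary}
For odd $p$, four-term progressions mix in $\SL_2(\Z_p)$, and hence in every $\SL_2(\Z/p^n\Z)$, with error $O(p^{-c})$. The constants are absolute.
\end{corollary}

\section{Preliminaries and notation}\label{s:prelim}

We write $A\ll B$ or $A=O(B)$ if $|A|\le CB$, and indicate the dependence of $C$ by subscripts. The uniform probability measure on a compact group $H$ is $m_H$. Complex conjugation is denoted by $\C$, and $|\omega|=\sum_i\omega_i$ for $\omega\in\{0,1\}^s$.

Writing $f_j=\E f_j+(f_j-\E f_j)$, we see that in Theorems~\ref{thm:four} and~\ref{thm:split} we may assume that one of the functions has mean zero. We may also assume that $q$ is large.

Suppose $u,w_1,\dots,w_s$ are functions on a product of $s$ finite sets, and $w_i$ is bounded and does not depend on the $i$-th variable. Then $s$ applications of the Cauchy-Schwarz inequality give the \emph{box inequality}
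\begin{equation}\label{eq:box}
|\E\, uw_1\cdots w_s|^{2^s}\le\E_{x^0,x^1}\prod_{\omega\in\{0,1\}^s}\C^{|\omega|}u(x^\omega),
\qquad x^\omega:=(x_1^{\omega_1},\dots,x_s^{\omega_s}).
\end{equation}
By H\"older's inequality, both sides may be averaged over further parameters.

We quote the following facts.

\begin{enumerate}
\item[(LW)] On a geometrically irreducible affine variety over $\F_q$ of bounded complexity, a non-zero regular function of bounded degree vanishes at a proportion $O(1/q)$ of the rational points \cite{LW}.
\item[(W)] Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over $\F_q$, and let $X^\circ$ be the complement of $s$ geometric points. Let $T$ be a one-dimensional torus, $\theta$ a non-trivial character of $T(\F_q)$, and $\rho:X^\circ\to T$ a morphism. Suppose that $\rho$, viewed over $\overline\F_q$ as a rational function on $X$, has a simple zero. Then
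\[
\Bigl|\sum_{x\in X^\circ(\F_q)}\theta(\rho(x))\Bigr|\le(2g-2+s)\sqrt q .
\]
This is Weil's bound for the pull-back of the Lang sheaf of $\theta$, which is tame and is ramified at the simple zero; see \cite{De}. We also use Weil's bounds for Kloosterman sums and for products of multiplicative characters on the line.
\item[(G)] If $\chi$ is a non-linear irreducible character of $\SL_d(\F_q)$ and $g$ is not central, then $|\chi(g)|\ll q^{-1/2}\chi(1)$ \cite{Gl}.
\end{enumerate}

Finally, let $q\geq5$ be odd. Non-trivial irreducible representations of $\PSL_2(\F_q)$ have dimension at least $(q-1)/2$. Non-linear irreducible characters of $\PGL_2(\F_q)$ have degree at least $q-1$, and absolute value at most $2$ on involutions.

\section{Functions that are polynomial on many cubes}\label{s:cubes}

This section provides our substitute for Szemer\'edi's theorem. Fix $k\ge2$, a finite abelian group $T$ written multiplicatively, and a map $\Phi$ from a subset $B\subseteq T$ to an additive group. An \emph{$n$-cube} is a tuple $(t,h_1,\dots,h_n)\in T^{n+1}$; its vertices are the points $th_1^{\omega_1}\cdots h_n^{\omega_n}$. We call it \emph{flat} if its vertices lie in $B$ and the alternating sum of $\Phi$ over each $k$-dimensional face is zero. Let $\delta_n$ be the proportion of $n$-cubes that are flat.

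\begin{lem}\label{lem:flat}
For $n\ge k$ we have $\delta_n\ge(\delta_k/2)^{C}$, where $C$ depends only on $n$.
\end{lem}

\begin{proof}
It suffices to bound $\delta_{n+1}$ from below in terms of $\delta_n$. For $I\subset\{1,\dots,n\}$ with $\#I=k-1$, let $D_I\Phi(t)$ be the alternating sum of $\Phi$ over the cube $(t,(h_r)_{r\in I})$, when it is defined. In a flat cube, all faces with direction set $I$ have the same alternating sum.

Put $\epsilon=\delta_n/2^{n+1}$. Given $(h_r)_{r\in I}$, call a value \emph{popular} if $D_I\Phi$ attains it on a proportion at least $\epsilon$ of $T$. Choose $r\notin I$. In a flat cube $D_I\Phi(t)=D_I\Phi(th_r)$, and $th_r$ is uniform given $t$ and $(h_{r'})_{r'\in I}$. Hence the flat cubes with $D_I\Phi(t)$ unpopular form a proportion at most $\epsilon$ of all cubes.

Thus a proportion at least $\delta_n/2$ of all cubes are flat and have every $D_I\Phi(t)$ popular. For fixed $h$, they fall into at most $\epsilon^{-2^n}$ classes according to these values. If $(t,h)$ and $(t',h)$ are in the same class, then $(t,h,t'/t)$ is a flat $(n+1)$-cube. By the Cauchy-Schwarz inequality, $\delta_{n+1}\ge\epsilon^{2^n}\delta_n^2/4$.
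\end{proof}

\begin{lem}\label{lem:bezout}
Let $\ell$ be a map from $B$ to a right $T$-module, and let $\Phi(t)=(\ell(t),\ell(t)t)$. If $(t,h_1,\dots,h_{2k-1})$ is flat, then $\ell(t)\prod_r(1-h_r)=0$.
\end{lem}

\begin{proof}
Consider the commuting operators
\[
D_r\ell(t)=\ell(t)-\ell(th_r),\qquad D'_r\ell(t)=\ell(t)-\ell(th_r)h_r .
\]
By flatness, a product of $k$ distinct $D_r$ annihilates $\ell$ on each face with those directions, and so does a product of $k$ distinct $D'_r$. Now
\[
\ell(t)(1-h_r)=D'_r\ell(t)-(D_r\ell(t))h_r .
\]
Expand the product over $r$. Each term contains at least $k$ operators of the same kind, and therefore vanishes.
\end{proof}

\section{A mixing inequality for abelian extensions}\label{s:ext}

In this section we prove the inequality behind Theorems~\ref{thm:split} and~\ref{thm:scaled}. Let $H$ be a finite group and $V$ an abelian normal subgroup. We write $V$ and its dual $\wh V$ additively, except that $az$ denotes the product in $H$ of $a\in V$ and $z\in H$. The group $H/V$ acts on $V$ by conjugation, and on $\wh V$ by $(\lambda z)(a)=\lambda(zaz^{-1})$. Put
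\[
M_l(y):=1+y+\dots+y^{l-1}\in\operatorname{End}(V).
\]

\begin{definition}
Fix $k\ge2$. The pair $(H,V)$ is \emph{$C_0$-admissible} if the following hold.
\begin{enumerate}
\item[(A1)] For $1\le l\le k$ and $K\ge1$, we have $\PP_y(\#\ker M_l(y)>K)\le C_0K^{-1/C_0}$.
\item[(A2)] There is a random abelian subgroup $T\le H/V$, always generated by at most $C_0$ elements, such that $m_{H/V}\le C_0\,\E\, m_T$.
\item[(A3)] For $K\ge1$ there is an $H$-invariant subgroup $\M_K\le\wh V$ of order at most $C_0K^{C_0}$ such that, for all $\lambda\notin\M_K$,
\[
\PP\Bigl(\lambda\prod_{r=1}^{2k-1}(1-h_r)=0\Bigr)\le\frac1K .
\]
Here $T$ is chosen first, and then the $h_r$ are independent and uniform in $T$.
\end{enumerate}
\end{definition}

Condition (A3) is the form of local randomness that we need. In particular, it forces every character outside $\M_K$ to have a large orbit.

\begin{proposition}\label{prop:main}
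Suppose $(H,V)$ is $C_0$-admissible. For bounded $f_j$ on $H$, let $f_j'$ be the average of $f_j$ over the cosets of the annihilator $\M_K^\perp\le V$. Then
\[
|\Lambda(f_0,\dots,f_k)-\Lambda(f'_0,\dots,f'_k)|\le CK^{-c},
\]
where $C,c>0$ depend only on $k$ and $C_0$.
\end{proposition}

Throughout the section, constants depend only on $k$ and $C_0$. For $0<\delta\le1$, we write $\delta'\succcurlyeq\delta$ if $\delta'\ge(\delta/2)^C$ for such a constant $C$.

\subsection{Control by Gowers norms}
For $h\in V$ let $\Delta_hf(z)=f(z)\overline{f(hz)}$. For $h\in V^s$ let $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_s}$, and define
\[
\|f\|_{U^s}^{2^s}:=\E_{z\in H,\,h\in V^s}\Delta_hf(z).
\]
This is the average of the $2^s$-th powers of the Gowers norms of $f$ on the cosets of $V$.

\begin{lem}\label{lem:vn}
If $|\Lambda(f_0,\dots,f_k)|\ge\delta$, then $\|f_i\|_{U^k}\succcurlyeq\delta$ for every $i$.
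\end{lem}

\begin{proof}
For $a,b\in V$ we have $ax(yb)^j=(a+L_jb)\,xy^j$, where $L_j=xyM_j(y)\in\operatorname{End}(V)$. Fix $x,y$ with $\#\ker M_l(y)\le K$ for all $1\le l\le k$. Then $V_j:=(L_i-L_j)V$ has index at most $K$ for $j\ne i$.

Let $g_j(a)=f_j(axy^j)$. In $\E_{a,b}\prod_jg_j(a+L_jb)$, replace $b$ by $b+\sum_{j\ne i}b_j$ and $a$ by $a-\sum_{j\ne i}L_jb_j$. The $j$-th factor no longer depends on $b_j$. By \eqref{eq:box}, the $2^k$-th power of the absolute value of this average is at most $\E_{a\in V}\E_{h_j\in V_j}\Delta_hg_i(a)$.

For fixed $h_j$, the average over the other variables is non-negative. We may therefore enlarge each $V_j$ to $V$ at the cost of a factor $K$. Averaging over $x,y$ and using (A1), we get
\[
\delta\le kC_0K^{-1/C_0}+K\|f_i\|_{U^k}.
\]
The claim follows on choosing $K$ to be a large power of $2/\delta$.
\end{proof}

\subsection{Progressions of phases}
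A \emph{phase} is a bounded function $\phi$ such that $\phi(az)=\lambda(z)(a)\,\phi(z)$ for $a\in V$, where the \emph{frequency} $\lambda(z)\in\wh V$ depends only on $Vz$. It is \emph{$K$-oscillating} if $\lambda(z)\notin\M_K$ whenever $\phi(z)\ne0$. Products, conjugates and $V$-translates of phases are phases.

By Parseval's theorem, the fourth power of the $U^2$-norm of a bounded function on a coset of $V$ is at most its largest Fourier coefficient. Choosing such a coefficient on each coset, we obtain for every bounded $f$ a phase $\phi$ with
\begin{equation}\label{eq:U2}
\E f\phi\ge\|f\|_{U^2}^4 .
\end{equation}

For a non-empty set $I\subseteq\{0,\dots,k\}$, consider the following statement.
\begin{enumerate}
\item[$Q(I)$:] If $f_j$ is a phase for each $j\in I$, and one of these phases is $K$-oscillating, then $|\Lambda(f_0,\dots,f_k)|\le CK^{-c}$.
\end{enumerate}

\begin{lem}\label{lem:phases}
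The statement $Q(\{0,\dots,k\})$ holds.
\end{lem}

\begin{proof}
Let $\lambda_j$ be the frequency of $f_j$, suppose $f_i$ is $K$-oscillating, and let $\delta=|\Lambda(f_0,\dots,f_k)|$. The set of progressions $z_j=xy^j$ with given $Vx$ and $Vy$ is invariant under left and right multiplication by $V$. Hence its contribution to $\Lambda$ vanishes unless
\begin{equation}\label{eq:momentum}
f_i(z_i)\ne0,\qquad\sum_j\lambda_j(z_j)=0,\qquad\sum_j\lambda_j(z_j)z_j=0 .
\end{equation}
So \eqref{eq:momentum} has probability at least $\delta$.

Now take $x$ uniform in $H/V$, take $T$ as in (A2), take $s,u$ uniform in $T$, and set $z_j=xsu^j$. Then \eqref{eq:momentum} has probability at least $\delta/C_0$. Condition on $x$ and $T$, and let $S\subseteq T^2$ be the set of solutions $(s,u)$, of density $\delta_{x,T}$. Put
\[
\ell_j(t)=\lambda_j(xt)x,\qquad \Phi_j(t)=(\ell_j(t),\ell_j(t)t).
\]
On $S$ we have $\sum_j\Phi_j(su^j)=0$.

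The translation of $(s,u)$ by $(t_j^{-j},t_j)$ multiplies $su^l$ by $t_j^{l-j}$, and in particular fixes $su^j$. Consider the boxes spanned by one such translation for each $j\ne i$. By the Cauchy-Schwarz inequality, a proportion at least $\delta_{x,T}^{2^k}$ of them lie in $S$. Taking the alternating sum over such a box removes every $\Phi_j$ with $j\ne i$. It follows that the $k$-cube $(su^i,(t_j^{i-j})_{j\neq i})$ is flat for $\Phi_i$ on $B=\{t:f_i(xt)\ne0\}$.

By (A2), the subgroup of $(i-j)$-th powers has bounded index in $T$. So a proportion $\succcurlyeq\delta_{x,T}$ of all $k$-cubes are flat. By Lemmas~\ref{lem:flat} and~\ref{lem:bezout} and Jensen's inequality, with probability $\succcurlyeq\delta$ the point $z=xt$ satisfies
\[
f_i(z)\ne0\qquad\text{and}\qquad\lambda_i(z)z\prod_{r=1}^{2k-1}(1-h_r)=0 .
\]
Here $z$ is independent of $(T,h)$, and $\lambda_i(z)z\notin\M_K$. By (A3) this probability is at most $1/K$.
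\end{proof}

\subsection{Degree lowering and the proof of Proposition~\ref{prop:main}}
The \emph{dual function} at the index $m$ is
\[
F(z)=\E_y\prod_{j\ne m}f_j(zy^{j-m}),\qquad\text{so that}\quad\Lambda(f_0,\dots,f_k)=\E f_mF .
\]
It is \emph{of type $I$} if $f_j$ is a phase for each $j\in I$.

\begin{lem}\label{lem:lowering}
Let $m\notin I$, with $I$ possibly empty, and assume $Q(I\cup\{m\})$. Let $F$ be an average of dual functions at $m$ of type $I$. If $\|F\|_{U^k}\ge\delta$, then $\|F\|_{U^2}\succcurlyeq\delta$.
\end{lem}

\begin{proof}
It suffices to show, for $1\le s\le k-2$, that $\|F\|_{U^{s+2}}^{2^{s+2}}\ge\delta$ implies $\|F\|_{U^{s+1}}\succcurlyeq\delta$.

Let $S$ be the set of pairs $(Vz,h)$, $h\in V^s$, for which some $\lambda(z,h)\in\wh V$ satisfies
\[
|\E_{a\in V}\Delta_hF(az)\,\lambda(z,h)(a)|\ge\delta/2 .
\]
The density of $S$ is at least $\delta/2$. Extend $\lambda$ by zero outside $S$. There are phases $\phi_h$ of frequency $\lambda(z,h)$, vanishing when $(Vz,h)\notin S$, such that
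\[
\E_{z,h}\Delta_hF(z)\phi_h(z)\ge\delta^2/4 .
\]
All factors of $\Delta_hF(z)$ other than $F((h_1+\dots+h_s)z)$ are independent of some $h_i$. Expand this one factor by the definition of $F$, and apply \eqref{eq:box} in the variables $h_1,\dots,h_s$. We obtain
\[
\E\,\bigl|\Lambda(g_0,\dots,g_{m-1},\Psi,g_{m+1},\dots,g_k)\bigr|\succcurlyeq\delta,
\qquad\Psi:=\prod_\omega\C^{|\omega|}\phi_{h^\omega}.
\]
The expectation is over $h^0,h^1\in V^s$ and over the dual functions making up $F$. Each $g_j$ is a product of $V$-translates of $f_j$ and $\overline{f_j}$, and hence is a phase for $j\in I$.

The phase $\Psi$ has frequency $\sum_\omega(-1)^{|\omega|}\lambda(z,h^\omega)$. By $Q(I\cup\{m\})$, the part of $\Psi$ with frequency outside $\M_K$ contributes at most $CK^{-c}$. Take $K$ to be a large power of $2/\delta$. Then, for a proportion $\succcurlyeq\delta$ of the triples $(z,h^0,h^1)$, we have $(Vz,h^0)\in S$ and this frequency lies in $\M_K$.

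Since $1/\#\M_K\succcurlyeq\delta$, we may fix both the value of the frequency and $h^1$. Writing $h=h^0$, we find that a proportion $\succcurlyeq\delta$ of the pairs $(Vz,h)$ lie in $S$ and satisfy
\[
\lambda(z,h)=\sum_{i=1}^s\lambda_i(z,h),
\]
where $\lambda_i$ does not depend on $h_i$. Therefore
\begin{align*}
\E_{z,h}\,\E_{b\in V}\,\Delta_b\Delta_hF(z)\prod_i\overline{\lambda_i(z,h)(b)}
&=\E_{z,h}\Bigl|\E_a\Delta_hF(az)\prod_i\lambda_i(z,h)(a)\Bigr|^2\succcurlyeq\delta .
\end{align*}
By \eqref{eq:box} in the variables $h_1,\dots,h_s,b$, the left side is at most $\|F\|_{U^{s+1}}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We first prove $Q(I)$ for every non-empty $I$, by downward induction starting from Lemma~\ref{lem:phases}. Let $f_0,\dots,f_k$ be as in $Q(I)$, with $|\Lambda|=\delta$. Choose $m\notin I$, and let $F$ be the dual function at $m$.

Replacing $f_m$ by $\overline F$ gives $\Lambda=\|F\|_2^2\ge\delta^2$. By Lemmas~\ref{lem:vn} and~\ref{lem:lowering} and \eqref{eq:U2}, we can replace $f_m$ by a phase and retain $|\Lambda|\succcurlyeq\delta$. Now $Q(I\cup\{m\})$ gives $Q(I)$.

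To prove the proposition, it suffices to bound $\delta=|\Lambda|$ when some $f_i$ has average zero on every coset of $\M_K^\perp$. Let $F$ be the dual function at $i$, and put
\[
F'(z)=\tfrac12\bigl(F(z)-\E_{a\in\M_K^\perp}F(az)\bigr).
\]
Translates and negatives of dual functions are dual functions, so $F'$ is an average of dual functions. We have $\delta=2|\E f_iF'|\le2\|F'\|_2$. Replacing $f_i$ by $\overline{F'}$ gives $\Lambda=2\|F'\|_2^2$. As before, and using $Q(\{i\})$ in Lemma~\ref{lem:lowering}, there is a phase $\phi$ with $\E F'\phi\succcurlyeq\delta$.

The Fourier coefficients of $F'$ on cosets of $V$ vanish on $\M_K$. So we may take $\phi$ to be $K$-oscillating, and then $\E F\phi=2\E F'\phi$. By $Q(\{i\})$, we have $|\E F\phi|\le CK^{-c}$, which completes the proof.
\end{proof}

\section{Long progressions with diagonalizable step}\label{s:split}

Here we prove Theorem~\ref{thm:split}. Constants may depend on $d$ and $k$. Let $T$ be the diagonal subgroup of $G=\SL_d(\F_q)$, let $V=\{1+se_{12}:s\in\F_q\}$, and let $H=TV$.

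\begin{lem}
The pair $(H,V)$ is admissible with a constant depending only on $d$ and $k$. We may take $\M_K=0$ for $K\le(q-1)/4k$.
\end{lem}

\begin{proof}
An element $t\in T$ acts on $V$ and $\wh V$ by the scalar $t_{11}/t_{22}$, which is uniform on a subgroup of index at most $2$ in $\F_q^\times$. Thus $M_l(y)$ is invertible except with probability $2k/(q-1)$, which gives (A1). In (A2) we take the whole group $H/V\simeq T$.

For $\lambda\ne0$, the probability in (A3) is at most $4k/(q-1)$. So (A3) holds with $\M_K=0$ for $K\le(q-1)/4k$, and with $\M_K=\wh V$ for larger $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Suppose $\E f_i=0$. Let $g,g'\in G$ and $x_0,y_0\in H$ be independent and uniform, and put $x=g'x_0g^{-1}$ and $y=gy_0g^{-1}$. The law of $(x,y)$ is within $O(1/q)$ of the uniform law on $G\times Y$, and $xy^j=g'x_0y_0^jg^{-1}$.

Apply Proposition~\ref{prop:main} to the functions $z\mapsto f_j(g'zg^{-1})$ on $H$. The average to be estimated is then at most
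\[
\E_g\|f_i*m_{gVg^{-1}}\|_2+O(q^{-c}).
\]
The average over $g$ of the projections onto $gVg^{-1}$-invariant vectors is central. It acts on an irreducible representation $\pi$ by the scalar $\dim\pi^V/\dim\pi$. By (G), this scalar is $O(q^{-1/2})$ when $\pi$ is non-trivial. Hence $\E_g\|f_i*m_{gVg^{-1}}\|_2^2\ll q^{-1/2}$.
\end{proof}

Corollary~\ref{cor:sz} follows, since only a proportion $O(1/q)$ of the elements of $Y$ have order at most $k$.

\section{Littlewood-Paley decomposition and the scaled mixing inequality}\label{s:padic}

We now prove Theorem~\ref{thm:scaled} by removing one scale at a time, following \cite{MMS}. Let $G=\SL_2(\Z_p)$, let $G_n$ be the principal congruence subgroup of level $p^n$, and let $\mathfrak g=\mathfrak{sl}_2(\Z_p)$. Constants depend only on $k$. For $N\ge2$ put
\[
m=\lfloor N/2\rfloor,\qquad H=G/G_N,\qquad V=G_{N-m}/G_N\simeq\mathfrak g/p^m\mathfrak g .
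\]
We identify $\wh V$ with $\mathfrak g/p^m\mathfrak g$ by the trace form.

\begin{lem}\label{lem:padic}
The pair $(H,V)$ is admissible with a constant depending only on $k$. There is $C_1=C_1(k)$ such that, if $K:=p^{m/3k}/C_1\ge1$, we may take $\M_K^\perp=G_{N-1}/G_N$.
\end{lem}

\begin{proof}
Let $\tau=\tr y$, and let $\zeta^{\pm1}$ be the eigenvalues of $y$. On $\mathfrak g$ we have $\det M_l(y)=l\,U_l(\tau)^2$, where
\[
U_l(\tau)=\frac{\zeta^l-\zeta^{-l}}{\zeta-\zeta^{-1}}
\]
is a monic integer polynomial of degree $l-1$. The kernel of $M_l(y)$ on $V$ has order at most $|\det M_l(y)|_p^{-1}$.

Multiplying $y$ by $1+se_{12}$ adds $sy_{21}$ to $\tau$, and $\PP(|y_{21}|_p\le\epsilon)\ll\epsilon$. So $\tau$ lies in a given ball of radius $\epsilon$ with probability $O(\epsilon^{1/2})$. Since $|U_l(\tau)|_p$ can be small only near a root of $U_l$, condition (A1) follows.

For a primitive $\xi\in\mathfrak g$ let
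\[
T_\xi=\{a+b\xi:\ a,b\in\Z_p,\ a^2+b^2\det\xi=1\}.
\]
This is the group of points of a smooth one-dimensional commutative group. Its reduction modulo $p$ is cyclic of order $p\pm1$ or $2p$, and the kernel of the reduction is procyclic.

The Haar measures of $G$ and $T_\xi$ are, up to bounded factors, the Gelfand-Leray measures of their defining equations. In the polar coordinates $b\xi$, Lebesgue measure on $\mathfrak g$ has density $|b|_p^2\le1$, up to a bounded factor. Hence $m_G\ll\E_\xi m_{T_\xi}$ for $\xi$ uniform among primitive elements. This gives (A2).

For $h=a+b\xi\in T_\xi$ we have $h\lambda h^{-1}-\lambda=b[\xi,\lambda]h^{-1}$. Also $(\ad\xi)^3=-4\det\xi\cdot\ad\xi$. Write $h_r=a_r+b_r\xi$, and suppose $\lambda=p^{m-j}\lambda'$ with $\lambda'$ primitive and $j\ge1$. The event in (A3) then reads
\[
b_1\cdots b_{2k-1}(\det\xi)^{k-1}[\xi,\lambda']\equiv0\pmod{p^j}.
\]
It forces one of $b_r$, $\det\xi$ and $[\xi,\lambda']$ to vanish modulo $p^i$, where $i=\lceil j/3k\rceil$.

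Each of these events has probability $O(p^{-i})$. For the first, $b_r\equiv0$ forces $h_r\equiv\pm1$. For the second, the conic $\det\xi=0$ is smooth. For the third, $\ad\lambda'$ is non-zero modulo $p$. So the probability in (A3) is at most $C_1p^{-j/3k}$ for every $\lambda$ of order $p^j$.

Now let $\M_K=\{\lambda:p^j\lambda=0\}$, where $j\ge0$ is least with $C_1p^{-(j+1)/3k}\le1/K$. Its order is at most $(C_1K)^{9k}$, so (A3) holds. For $K=p^{m/3k}/C_1$ we have $j=m-1$, and $\M_K^\perp=p^{m-1}V=G_{N-1}/G_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scaled}]
Let $\Lambda_N$ be the value of $\Lambda$ on the averages of the $f_j$ over cosets of $G_N$. Proposition~\ref{prop:main} and Lemma~\ref{lem:padic} give
\[
|\Lambda_N-\Lambda_{N-1}|\ll p^{-c\lfloor N/2\rfloor};
\]
when $p^{m/3k}<C_1$ this bound is trivial. The averages converge to $f_j$ in $L^1$, and each $xy^j$ is Haar distributed. So $\Lambda_N\to\Lambda(f_0,\dots,f_k)$. Summing over $N>n$ proves the theorem.
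\end{proof}

\section{Four-term progressions with arbitrary step}\label{s:four}

This section is devoted to Theorem~\ref{thm:four}. Let $q$ be odd and large, and let $G=\SL_2(\F_q)$. Equip $M_2(\F_q)$ with the quadratic form $Q=\det$ and the bilinear form $\langle x,x'\rangle=Q(x+x')-Q(x)-Q(x')$. By the Cayley-Hamilton theorem, the points $x_j=xy^j$ satisfy
\begin{equation}\label{eq:rec}
x_{j+1}=\tau x_j-x_{j-1},\qquad\tau=\tr y=\langle x_j,x_{j+1}\rangle .
\end{equation}
The pair $(x_0,x_1)$ is uniform in $G^2$, and every isometry of $Q$ takes progressions to progressions.

The letters $v,w$ denote lines through the origin on which $Q$ is non-zero. Let $\pr_v$ be the orthogonal projection onto $v$, and let $r_v=1-2\pr_v$ be the associated reflection. For real $f$, put $\Delta_vf=f\cdot(f\circ r_v)$.

\subsection{Two reflections}
If $v\perp w$, then $r_v$ and $r_w$ commute. Define
\[
\mathcal B_{v,w}(F_2,F_3):=\E_{x_0\in G\cap v^\perp,\ x_1\in G\cap w^\perp}F_2(x_2)F_3(x_3).
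\]

\begin{lem}\label{lem:reflect}
For real bounded $f_0,\dots,f_3$,
\[
|\Lambda(f_0,\dots,f_3)|^4\le\E_{v\perp w}\mathcal B_{v,w}(\Delta_v\Delta_wf_2,\Delta_v\Delta_wf_3)+O(1/q).
\]
\end{lem}

\begin{proof}
Apply the Cauchy-Schwarz inequality, conditioning on $(x_0,\tau)$. This removes $f_0$ and introduces a conditionally independent copy $x_1'$ of $x_1$. Every trace is attained by $q^2+O(q)$ elements of $G$. So $(x_0,x_1,x_1')$ is within $O(1/q)$ of being uniform on the $q^8(1+O(1/q))$ triples with $\langle x_0,x_1\rangle=\langle x_0,x_1'\rangle$.

The map $(x_0,x_1,v)\mapsto(x_0,x_1,r_vx_1)$ sends the triples with $x_0\perp v$ and $x_1\not\perp v$ injectively into this set. There are $q^8(1+O(1/q))$ such triples. As $r_v$ fixes $x_0$, we have $x_j'=r_vx_j$, and so
\[
|\Lambda|^2\le\E_v\,\E_{x_0\in G\cap v^\perp,\ x_1\in G}\prod_{j=1}^3\Delta_vf_j(x_j)+O(1/q).
\]

Next condition on $(v,x_1,\tau)$. Outside an event of probability $O(1/q)$, the point $x_0$ ranges over a non-degenerate conic with $q\pm1$ points. The Cauchy-Schwarz inequality removes $\Delta_vf_1$ and introduces a second point $x_0'$ on that conic. The resulting law is within $O(1/q)$ of being uniform on a set of $q^9(1+O(1/q))$ quadruples $(v,x_1,x_0,x_0')$.

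The tuples $(v,w,x_0,x_1)$ with $w\perp v$, $x_0\perp v$ and $x_1\perp w$ also number $q^9(1+O(1/q))$. After a proportion $O(1/q)$ of them is discarded, the rule $x_0'=r_wx_0$ maps them injectively to such quadruples. Since $r_w$ fixes $x_1$, we have $x_j'=r_wx_j$, and the lemma follows.
\end{proof}

\subsection{A spectral estimate}
The next proposition is where the variation of the trace $\tau$ is exploited.

\begin{proposition}\label{prop:spectral}
Let $v\perp w$. If $F_2,F_3$ are bounded and invariant under $r_v$ and $r_w$, then
\[
\mathcal B_{v,w}(F_2,F_3)=\E F_2\cdot\E F_3+O(q^{-1/12}).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: coordinates.} The plane $\Pi=(v+w)^\perp$ is non-degenerate. Identify it with a quadratic \'etale algebra $E=\F_q[\sqrt\epsilon\,]$, so that $Q|_\Pi$ is a multiple of the norm. The norm one group $T$ of $E$ acts simply transitively on each circle $\{c\in\Pi:Q(c)=n\}$ with $n\ne0$.

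To $x\in G$ attach its projection $c\in\Pi$ and the point
\[
P=(A,B)=(Q(\pr_vx),Q(\pr_wx)).
\]
Then $Q(c)=n(P):=1-A-B$, and $F_2,F_3$ are functions of $(P,c)$. When $AB\ne0$, the point $P$ lies in a fixed coset of $\Gamma=(\F_q^{\times})^2\times(\F_q^{\times})^2$, the group of pairs of non-zero squares. Let $X$ be this coset with the line $n(P)=0$ removed.

By (LW), we may discard the progressions for which $\tau\in\{0,\pm1\}$, or for which $x_2$ or $x_3$ does not lie over $X$. Put $s=\tau-\tau^{-1}$. By \eqref{eq:rec}, the conditions $x_0\perp v$ and $x_1\perp w$ are equivalent to
\[
\pr_vx_3=s\pr_vx_2,\qquad\pr_wx_3=\tau\pr_wx_2 .
\]
So if $x_2$ has coordinates $(P,c)$, then $x_3$ has coordinates $(\gamma_\tau P,rc)$, where $\gamma_\tau=(s^2,\tau^2)\in\Gamma$ and $r\in E$. The conditions $Q(x_3)=1$ and $\langle x_2,x_3\rangle=\tau$ prescribe the norm and the trace of $r$. They say that the two conjugates of $r$ are the roots of
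\begin{equation}\label{eq:quad}
n(P)\,r^2-\mu r+n(\gamma_\tau P),\qquad\mu:=\tau-2sA-2\tau B .
\end{equation}
Expanding, the discriminant of \eqref{eq:quad} is
\begin{equation}\label{eq:disc}
D(P,\tau)=\tau^2-4(1-A/\tau^2)(1-B).
\end{equation}
Thus $r=(\mu+\sigma\sqrt\epsilon)/2n(P)$, where $\sigma\in\F_q$ and $\epsilon\sigma^2=D(P,\tau)$. We conclude that
\[
\mathcal B_{v,w}(F_2,F_3)=\E_{(P,c)}F_2\cdot\mathsf MF_3+O(1/q),\qquad
\mathsf MF(P,c):=\frac1q\sum_{\tau,r}F(\gamma_\tau P,rc),
\]
where $P$ and $\gamma_\tau P$ are restricted to $X$.

The operator $\mathsf M$ commutes with $T$. For a character $\theta$ of $T$, let $\mathsf M_\theta$ be its restriction to the $\theta$-isotypic subspace. Let $\chi$ be the quadratic character of $\F_q$. There are $1+\chi(\epsilon D)$ choices of $r$, and accordingly we write $\mathsf M_1=\mathsf M'+\mathsf M''$.

The operator $\mathsf M'$ is the restriction to $X$ of a convolution operator on $\Gamma$. The eigenvalues of the latter are
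\[
\frac1q\sum_\tau\chi_1^2(\tau^2-1)\,(\chi_2\overline{\chi_1})^2(\tau),
\]
for multiplicative characters $\chi_1,\chi_2$. By Weil's bound they are $O(q^{-1/2})$, unless $(\chi_1,\chi_2)$ is trivial on $\Gamma$. So $\mathsf M'$ contributes $\E F_2\cdot\E F_3+O(q^{-1/2})$. It remains to show that $\mathsf M''$, and each $\mathsf M_\theta$ with $\theta\ne1$, has norm $O(q^{-1/12})$.

\emph{Step 2: counting hexagons.} Let $N_l$ be the number of solutions of
\[
\gamma_{\tau_1}\gamma_{\tau_2}^{-1}\gamma_{\tau_3}\cdots\gamma_{\tau_l}^{\pm1}=1 .
\]
If $\gamma_\tau\gamma_{\tau'}^{-1}=(g',g'')$, then $u=\tau'^2$ satisfies $(g''u-1)^2=g'g''(u-1)^2$. This is an identity in $u$ only when $(g',g'')=1$. Thus $\gamma_\tau\gamma_{\tau'}^{-1}=g$ has $O(1)$ solutions for $g\ne1$, and $O(q)$ solutions for $g=1$. Consequently $N_1=0$, $N_2\ll q$, and $N_l\ll q^{l-2}+qN_{l-2}$. In particular,
\[
N_3\ll q,\qquad N_4\ll q^2,\qquad N_6\ll q^4 .
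\]

A solution with $l=6$ will be called a \emph{hexagon}. Its vertices are the partial products $g_0=1,g_1,\dots,g_5$, and each edge is oriented from its even vertex to its odd vertex. A hexagon is \emph{simple} if its vertices are distinct. The number of non-simple hexagons is $O(N_2N_4+N_3^2)=O(q^3)$.

\emph{Step 3: the trace.} We have
\begin{equation}\label{eq:trace}
\tr(\mathsf M_\theta\mathsf M_\theta^*)^3=q^{-6}\sum_{\text{hexagons}}\ \sum_{P}\ \sum_{r_1,\dots,r_6}\theta(r_1r_2^{-1}r_3r_4^{-1}r_5r_6^{-1}).
\end{equation}
Here $P$ ranges over the points with $g_iP\in X$ for all $i$, and $r_i$ solves \eqref{eq:quad} for the $i$-th edge. The non-simple hexagons contribute $O(1/q)$.

Fix a simple hexagon. If its $i$-th edge starts at $(g',g'')$ and $u=\tau_i^2$, then by \eqref{eq:disc} its discriminant $D_i$ vanishes on the irreducible hyperbola
\[
(1-g'A/u)(1-g''B)=u/4 .
\]
This curve determines $u$, $g'$ and $g''$, and hence both ends of the edge. So the six hyperbolas are distinct. The six lines $n(g_iP)=0$ and the line $B=0$ are distinct as well. Therefore, for all but $O(1)$ values of $A$, these thirteen curves meet the line with first coordinate $A$ in thirteen distinct points.

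Fix such an $A$, and write $B=\beta b^2$ with $\beta$ fixed. The polynomials $D_i(b)$ have simple roots and are pairwise coprime. Hence the equations $\epsilon\sigma_i^2=D_i(b)$, $1\le i\le6$, define a geometrically irreducible curve of bounded genus. On this curve, $\rho=r_1r_2^{-1}\cdots r_6^{-1}$ is a rational map to $T$ of bounded degree.

We claim that $\rho$ has a simple zero. Let $b_0$ be a root of $n(g_1P)$. It is a simple root, and no $D_i$ and no other $n(g_iP)$ vanishes there. So the curve is unramified over $b_0$, and all choices of signs for the $\sigma_i$ occur above it. The first two edges end at $g_1$. For each of them, one root of \eqref{eq:quad} vanishes simply at $b_0$ and the other is a unit. For the remaining edges both roots are units. Choose the vanishing root for $r_1$ and the unit for $r_2$. This gives the required zero.

By (W), the sum over $b$ and the $r_i$ is $O(\sqrt q)$ when $\theta\ne1$. Each simple hexagon therefore contributes $O(q^{3/2})$ to the sum in \eqref{eq:trace}, and the trace is $O(q^{-1/2})$.

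For $\mathsf M''$ the corresponding sum is $\sum_b\chi(D_1(b)\cdots D_6(b))$, which is again $O(\sqrt q)$. Taking sixth roots completes the proof.
\end{proof}

\subsection{Control by Fourier coefficients and the proof of Theorem~\ref{thm:four}}
Fix a non-trivial additive character $\psi$ of $\F_q$. For $\ell\in M_2(\F_q)$ put
\[
e_\ell(x)=\psi(\tr\ell x),\qquad\wh f(\ell)=\E_{x\in G}f(x)e_\ell(x).
\]
If $\ell\ne0$, then
\begin{equation}\label{eq:decay}
|\E_{x\in G}\,e_\ell(x)|\ll q^{-3/2}.
\end{equation}
Indeed, by two-sided invariance we may take $\ell=\operatorname{diag}(1,\nu)$. The sum over $G$ then equals $q\sum_{a\ne0}\psi(a+\nu/a)$.

\begin{lem}\label{lem:rect}
For real bounded $f$, we have $\E_{v\perp w}|\E\,\Delta_v\Delta_wf|\ll\|\wh f\|_\infty^2+q^{-1/2}$.
\end{lem}

\begin{proof}
Fix $v$ and let $g=\Delta_vf$. The orthogonal group of $v^\perp$ is $\{\pm1\}\times\PGL_2(\F_q)$. Let $\Omega\simeq\PSL_2(\F_q)$ be its derived subgroup, let $\mathsf P$ denote projection onto $\Omega$-invariant vectors, and put $g'=g-\mathsf Pg$. With the inner product of $L^2(G)$,
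\[
|\E\,\Delta_v\Delta_wf|=|(g,r_wg)|\le\|\mathsf Pg\|_2^2+|(g',r_wg')|.
\]
The operator $\E_wr_w$ is central. By the character bounds in Section~\ref{s:prelim}, it has norm $O(1/q)$ on every irreducible representation that is non-trivial on $\Omega$. Applying this to $g'\otimes g'$ gives
\[
\E_w|(g',r_wg')|^2\le\E_{h\in\Omega}|(g',hg')|^2+O(1/q)\ll1/q .
\]
The last step is Schur orthogonality together with the dimension bound for $\Omega$.

For $a\in v$ with $Q(a)\ne1$, the group $\Omega$ is transitive on the slice $\{x\in G:\pr_vx=a\}$. This slice has $q^2+O(q)$ points, and $r_vx=x-2a$ on it. If moreover $a\ne0$, the slice equals $G\cap(G+2a)$. Extend $f$ by zero to $M_2(\F_q)$. By Parseval's theorem,
\[
\E_v\|\mathsf P\Delta_vf\|_2^2\ll q^{-8}\sum_{h\in M_2(\F_q)}\Bigl|\sum_xf(x)f(x+h)\Bigr|^2+\frac1q\ll\sum_\ell|\wh f(\ell)|^4+\frac1q .
\]

We bound the last sum by the Stein-Tomas argument, as in \cite{MT}. Suppose $|\wh f(\ell)|\ge\eta$ for $L$ frequencies. Pairing $f$ with a suitable unimodular combination of these $e_\ell$ and using \eqref{eq:decay}, we get
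\[
L^2\eta^2\le L+O(L^2q^{-3/2}).
\]
So $L\le2\eta^{-2}$ when $\eta\ge Cq^{-3/4}$. By dyadic summation, the coefficients above this threshold contribute $O(\|\wh f\|_\infty^2)$. The others contribute $O(q^{-3/2}\sum_\ell|\wh f(\ell)|^2)=O(q^{-1/2})$.
\end{proof}

\begin{corollary}\label{cor:control}
For complex bounded $f_0,\dots,f_3$ and every $j$,
\[
|\Lambda(f_0,\dots,f_3)|\ll\|\wh f_j\|_\infty^{1/2}+q^{-1/48}.
\]
\end{corollary}

\begin{proof}
By passing to real and imaginary parts, we may assume that the functions are real. For $j=2,3$, combine Lemma~\ref{lem:reflect}, Proposition~\ref{prop:spectral} and Lemma~\ref{lem:rect}. For $j=0,1$, reverse the progression.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $\E f_i=0$, and suppose for contradiction that $\delta:=|\Lambda(f_0,\dots,f_3)|\ge q^{-c}$ with $c=10^{-4}$.

Let $j\ne i$, and let $F$ be the dual function at $j$. Replacing $f_j$ by $\overline F$ gives $\Lambda=\|F\|_2^2\ge\delta^2$. By Corollary~\ref{cor:control}, $|\wh F(\ell_j)|\gg\delta^4$ for some $\ell_j$. In other words, we can replace $f_j$ by $e_{\ell_j}$ and retain $|\Lambda|\gg\delta^4$. Doing this for each of the three indices $j\ne i$ in turn leaves $|\Lambda|\gg\delta^{64}$.

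Now let $F$ be the dual function at $i$, and let $F'=F-\E F$. Since $\E f_i=0$, we have $\|F'\|_2\gg\delta^{64}$. Replacing $f_i$ by $\overline{F'}$ gives $\Lambda=\|F'\|_2^2\gg\delta^{128}$. As $128c<1/48$, the error term in Corollary~\ref{cor:control} is negligible here, as it was in the preceding steps. Hence $|\wh{F'}(\ell_i)|\gg\delta^{256}$ for some $\ell_i$, which is necessarily non-zero. By \eqref{eq:decay},
\[
|\Lambda(e_{\ell_0},\dots,e_{\ell_3})|=|\wh F(\ell_i)|\gg\delta^{256}.
\]

On the other hand,
\[
\Lambda(e_{\ell_0},\dots,e_{\ell_3})=\E_y\E_x\,e_{\ell(y)}(x),\qquad\ell(y):=\sum_{j=0}^3y^j\ell_j .
\]
Restricting to diagonal $y$ shows that $\ell(y)$ is not identically zero on $\SL_2(\overline\F_q)$. By (LW) and \eqref{eq:decay}, this average is $O(1/q)$. For large $q$ this contradicts $\delta\ge q^{-c}$, and the theorem is proved.
\end{proof}

\end{document}
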